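# The sharp decoupling threshold for diffusivity of one-dimensional random walks in dynamic random environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baldasso, Hilário, Kious and Teixeira proved a small polynomial lower bound on the fluctuations of a one-dimensional random walk in a dynamic random environment. They assume symmetry, the FKG inequality, weak interaction, and polynomial decoupling with a very large exponent α. Assuming only stationarity and their decoupling condition with α > 3, we prove an annealed invariance principle. The limiting variance is positive unless the walk is deterministic. The invariance principle can fail at α = 3.

## 1. Introduction

Let $\omega:\mathbb Z^2\to[0,1]$ be a random field that is *stationary*, meaning that its law is invariant under translations of $\mathbb Z^2$. Given $\omega$, the walk $X$ starts at $0$. From site $x$ at time $t$ it steps to $x+1$ with probability $\omega(x,t)$, and to $x-1$ otherwise. We write $\mathbb P$ for the annealed law. The model of [1] is $\omega=\frac12+\delta\operatorname{sgn}f$, for a random field $f$ and $\delta\in[0,\frac12]$.

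The following decoupling condition was introduced in [1]. It passes from $f$ to $\omega$.

**(D$_\alpha$)** For each integer $r\ge2$ and each rectangle $R$ with sides $w,h\ge1$, the field $\omega$ can be coupled with a field $\omega'$ such that
$$\mathbb P(\omega'\ne\omega)\le C(w+r)(h+r)r^{-\alpha},$$
and $\omega'|_A$, $\omega'|_B$ are independent whenever $A\subset R$ and $B\subset\mathbb Z^2$ are at $\ell^1$-distance greater than $r$.

### Previous results

The main theorem of [1] assumes that $f$ is stationary and reflection symmetric, and satisfies FKG and (D$_\alpha$) for a large $\alpha$. For sufficiently small $\delta$ it gives $\xi>0$ with
$$\inf_{n\ge1}\mathbb P(|X_n|\ge n^\xi)>0. \tag{1}$$
The proof yields $\xi<10^{-4}$ and requires $\alpha>1+1/\xi$. As noted in [1], the work of Blondel, Hilário and Teixeira [5] gives a law of large numbers for $\alpha>10$.

The known central limit theorems use additional structure. They cover Markov environments with uniform mixing [8, 13], weakly interacting walks in environments with a spectral gap [3], and particular models such as the contact process [12]. For polynomial mixing, the strongest general result I know is due to Allasia, Baldasso, Blondel and Teixeira [2]. They prove a CLT in any dimension for uniformly elliptic walks, provided one can construct an auxiliary mixing field of points at which the environment renews exactly (their *random Markov property*). They construct such fields for Boolean percolation and renewal chains. To my knowledge, no CLT was known under (D$_\alpha$) alone, for any $\alpha$.

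### New results

**Theorem 1.** Let $\omega$ be stationary and satisfy (D$_\alpha$).

**(a)** If $\alpha>3$, there are $v\in[-1,1]$, $\sigma\ge0$ and $c>0$ such that
$$\mathbb EX_n=vn+O(n^{1/2-c}),\qquad \operatorname{Var}X_n=\sigma^2n+O(n^{1-c}),$$
and $\big((X_{\lfloor nt\rfloor}-vnt)/\sqrt n\big)_{t\ge0}$ converges in law to $\sigma$ times a standard Brownian motion.

**(b)** If $\alpha>3$, and we exclude the two deterministic environments $\omega\equiv0$ and $\omega\equiv1$, then $\sigma>0$. Moreover, the Kolmogorov distance from $(X_n-vn)/(\sigma\sqrt n)$ to the standard Gaussian is $O(n^{-c})$.

**(c)** If $2<\alpha\le3$, then $X_n/n$ converges almost surely to a constant $v$, and $\mathbb E(X_n-vn)^2\le n^{4-\alpha+o(1)}$.

Thus for $\alpha>3$, (1) holds with $\xi=\frac12$ for every $\delta<\frac12$, without symmetry or FKG. This exponent is optimal when $v=0$. By the decoupling estimates of [1, §6], parts (a) and (b) apply to the confetti model with radius tail exponent greater than $3$. They also apply to the Gaussian fields of [1] with kernel decay exponent greater than $9/2$, including Bargmann–Fock.

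The threshold $3$ and the exponent in (c) are sharp, even under the other hypotheses of [1].

**Theorem 2.** For each $\alpha\in(2,3]$ there is a stationary field $f$, invariant in law under spatial reflection and under $f\mapsto-f$, that satisfies FKG and (D$_\alpha$) and has the following property. For every $\delta\in(0,\frac12]$, the invariance principle of Theorem 1(a) fails, $\operatorname{Var}X_n\ge cn^{4-\alpha}$, and
$$\liminf_{n\to\infty}\mathbb P\Big(\max_{t\le n}|X_t|\ge n^{1/(\alpha-1)}\Big)>0 .$$

For $\alpha>3$, Theorem 1 answers open problems (a), (c) and (d) of [1], and the symmetry and FKG parts of problem (b). Problem (e) asks about anomalous diffusion. It cannot occur for $\alpha>3$, and it does occur for $2<\alpha<3$.

The proof needs mixing only in the time direction. Define
$$\mu(N,r)=\sup\Big|\sum_{j=1}^N\operatorname{Cov}(G_j,H_j)\Big|.$$
Here the $G_j$ range over functions of $\omega$ on $[-N,N]\times[-N,0)$ with $\sum_j|G_j|\le1$. The $H_j$ range over functions of $\omega$ on $[-N,N]\times[r,N]$ with $|H_j|\le1$.

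**(M$_\gamma$)** For some $\theta_0\in(0,1)$, we have $\mu(N,N^{\theta_0})=O(N^{-\gamma})$.

**Theorem 3.** Let $\omega$ be stationary and satisfy (M$_\gamma$).

**(a)** If $\gamma>1$, the conclusions of Theorem 1(a) hold.

**(b)** If also $q:=\mathbb E[(1-\omega(0,0))\,\omega(2,0)]>0$, the conclusions of Theorem 1(b) hold.

**(c)** If $0<\gamma<1$, then $X_n/n\to v$ almost surely for a constant $v$, and $\mathbb E(X_n-vn)^2\le Cn^{2-\gamma}$.

For example, let $\omega(x,t)$ be a function of the state of site $x$ at time $t$ in a stationary, translation-invariant Markov process with an $L^2$ spectral gap, such as the East model. The Markov property gives $\mu(N,r)\le CNe^{-cr}$, so Theorem 3 applies with no restriction on the strength of the interaction.

All our results are annealed. They use the ordering of trajectories, so they do not cover the higher-dimensional or longer-range walks of [2].

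### Method

We use the monotone coupling of [5, 9, 1]. We cut time into blocks separated by gaps and compare dyadic scales. This is classical for mixing sequences [10], and related comparisons are used for the speed of the walk in [6, 7].

The difficulty is that the environment seen from the walker is not known to mix. Two maximal inequalities for stationary monotone maps (Lemma 5) take the place of this information. To prove $\sigma>0$, we apply the second of them to time-averaged trajectories, which are still ordered.

Throughout, $c,C$ are positive constants that may change from line to line, and $W_p$ is the $L^p$ Wasserstein distance between laws.

## 2. The flow and two lemmas

In Sections 2–4 we assume (M$_\gamma$). Let $U(y,t)$ be i.i.d. uniform on $[0,1]$ and independent of $\omega$. Put
$$\eta(y,t)=\mathbf 1\{U(y,t)<\omega(2y-t,t)\},\qquad \phi_t(y)=y+\eta(y,t),\qquad \Phi_{s,t}=\phi_{t-1}\circ\dots\circ\phi_s .$$
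The field $\eta$ is stationary. Each $\Phi_{s,t}:\mathbb Z\to\mathbb Z$ is nondecreasing, and $0\le\Phi_{s,t}(y)-y\le t-s$. Let $Y_n=\Phi_{0,n}(0)$. Then $(2Y_n-n)_{n\geq 0}$ has the law of $X$, so it suffices to study $Y$.

Fix $\theta\in(\theta_0,1)$ and put $r_N=\lceil N^\theta\rceil$.

**Lemma 4.** Fix an integer $a\ge1$, and let $|t|\le aN$. Let $G$, $J$ and $H_j$ be functions of $\eta$ on $[-aN,aN]^2$, where $J$ takes at most $aN$ values and $j$ ranges over these values. Suppose that $|G|,|H_j|\le1$, that $G$ and $J$ depend only on times $<t-r_N$, and that the $H_j$ depend only on times $\ge t$. Then, with $h(j)=\mathbb EH_j$,
$$\big|\mathbb E[G\,(H_J-h(J))]\big|\le C_aN^{-\gamma}.$$

*Proof.* The expectation equals $\sum_j\operatorname{Cov}(G\mathbf 1_{J=j},H_j)$. The two arguments of each covariance use disjoint sets of the variables $U$, so we may replace them by their conditional expectations given $\omega$. After a time shift, the sum is bounded in absolute value by $\mu(3aN,r_N)$. Finally, $r_N\ge(3aN)^{\theta_0}$ for large $N$. ∎

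In every application below, $a$ is independent of $N$. We often use the following consequence. Suppose instead that the $H_j$ are bounded by $CN$ and all have the law of a variable $H'$, which we take independent of $J$. Applying the lemma to indicators gives, for $1\le p\le3$,
$$d_{\rm TV}\big((J,H_J),(J,H')\big)\le CN^{-\gamma},\qquad \big|\|H_J\|_p-\|H'\|_p\big|\le CN^{1-\gamma/p}. \tag{2}$$

The next lemma uses no mixing.

**Lemma 5.** Let $\Psi:\mathbb Z\to\mathbb R$ be random and nondecreasing, with $F(x)=\Psi(x)-x$ stationary. For $0<\varepsilon\le1$ and $K\ge8$, define
$$M^\varepsilon(j)=\sup_x\big(|F(j+x)|-\varepsilon|x|\big)_+,\qquad L^K(j)=\sup_x\big(|\Psi(j+x)-\Psi(j)|-K|x|\big)_+ .$$
Then for $1<p\le3$, with an absolute constant $C$,
$$\|M^\varepsilon(j)\|_p\le C\varepsilon^{-1}(\|F(0)\|_p+1),\qquad \|L^K(j)\|_p\le CK^{-1/3}\|F(0)\|_p .$$

*Proof.* By stationarity take $j=0$.

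Suppose $h:=|F(x)|>\varepsilon|x|$. By monotonicity, $|F(y)|\ge h/2$ for all integers $y\in[x,x+h/2]$ if $F(x)>0$, and for all integers $y\in[x-h/2,x]$ if $F(x)<0$. There are at least $h/2$ such integers, and each satisfies $|y|\le2h/\varepsilon\le4|F(y)|/\varepsilon$. Hence
$$(M^\varepsilon(0)/2)^p\le\sum_y|F(y)|^{p-1}\mathbf 1\{|y|\le4|F(y)|/\varepsilon\}.$$
The right side has mean at most $\mathbb E\big[|F(0)|^{p-1}(8|F(0)|/\varepsilon+1)\big]$. This proves the first bound.

Now suppose $h:=|\Psi(x)-\Psi(0)|>K|x|$. The reals $z$ between $\Psi(0)$ and $\Psi(x)$ with $|z|\ge h/4$ form a set of measure at least $h/2$. Each of them satisfies $k(z):=\lfloor4|z|/K\rfloor\ge|x|$. Hence
$$(L^K(0)/4)^p\le\int_{\mathbb R}|z|^{p-1}\mathbf 1\{\Psi(-k(z))\le z\le\Psi(k(z))\}\,dz .$$
For an integer $k\ge0$, monotonicity and stationarity give
$$\mathbb P(\Psi(-k)\le z\le\Psi(k))=\mathbb P(\Psi(k)\ge z)-\mathbb P(\Psi(-k)>z)=\mathbb P(|F(0)-z|\le k).$$
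If $|F(0)-z|\le k(z)$, then $|z|\le2|F(0)|$ and $|F(0)-z|\le8|F(0)|/K$. So the integral has mean at most $\mathbb E\big[(2|F(0)|)^{p-1}\cdot16|F(0)|/K\big]$. This proves the second bound. ∎

If $|F|\le CN$, the supremum defining $L^K(j)$ may be restricted to $|x|\le CN$. This will let us apply (2) to $L^K$.

## 3. Approximate additivity and the limit theorems

Write
$$m_n=\mathbb EY_n,\qquad \bar Y_n=Y_n-m_n,\qquad S_p(N)=1+\max_{n\le N}\|\bar Y_n\|_p .$$
Let $F_{t,n}(y)=\Phi_{t,t+n}(y)-y-m_n$. For deterministic $y$ this variable has the law of $\bar Y_n$. For $0<\varepsilon\le\frac12$ put
$$\mathcal E_p(N,\varepsilon)=\varepsilon S_p(N)+\varepsilon^{-7}S_p(r_N)+N^{1-\gamma/p}.$$

**Lemma 6.** Let $1<p\le3$, and let $t,n\ge0$ with $t+n\le N$. Put $s=(t-r_N)_+$ and $J=Y_s+\lfloor m_{t-s}\rfloor$. Then, with $C$ independent of $t,n,N,\varepsilon$,
$$\|Y_t-J\|_p+\|Y_{t+n}-Y_t-m_n-F_{t,n}(J)\|_p\le C\mathcal E_p(N,\varepsilon). \tag{3}$$
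If $\bar Y'_n$ is an independent copy of $\bar Y_n$, then
$$|m_{t+n}-m_t-m_n|+W_p(\bar Y_{t+n},\bar Y_t+\bar Y_n')\le C\mathcal E_p(N,\varepsilon). \tag{4}$$

*Proof.* Apply Lemma 5 to $F=F_{s,t-s}$, with $j=\lfloor m_s\rfloor$. We have
$$|Y_t-J|\le1+|F_{s,t-s}(Y_s)|\le1+\varepsilon^4|Y_s-j|+M^{\varepsilon^4}(j).$$
Therefore $\|Y_t-J\|_p\le C\big(\varepsilon^4S_p(N)+\varepsilon^{-4}S_p(r_N)\big)$.

Next apply Lemma 5 to $F=F_{t,n}$, with $K=\varepsilon^{-3}$. We have
$$|F_{t,n}(Y_t)-F_{t,n}(J)|\le(K+1)|Y_t-J|+L^K(J).$$
The variable $J$ depends only on times $<t-r_N$, or is deterministic. So (2) gives
$$\|L^K(J)\|_p\le C\varepsilon S_p(N)+CN^{1-\gamma/p}.$$
Since $F_{t,n}(Y_t)=Y_{t+n}-Y_t-m_n$, this proves (3).

By (2), the variables $J+F_{t,n}(J)$ and $J+\bar Y_n'$ can be coupled to agree outside an event of probability $CN^{-\gamma}$. Both are $O(N)$. Together with (3), this gives
$$W_p(Y_{t+n}-m_n,\;Y_t+\bar Y_n')\le C\mathcal E_p(N,\varepsilon).$$
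Comparing means and then centring gives (4). ∎

**Lemma 7.** If $0<\gamma<1$, then $S_2(N)\le CN^{1-\gamma/2}$. If $\gamma>1$, then $S_p(N)\le C\sqrt N$ for $2\le p<\min(3,2\gamma)$.

*Proof.* Put $\zeta=\max(\frac12,1-\frac\gamma2)$, $c_0=\zeta(1-\theta)/8$, and
$$B_k=\max_{1\le n\le2^k}n^{-\zeta}(1+\|\bar Y_n\|_p).$$
For large $k$ and $2^k<N\le2^{k+1}$,
$$\mathcal E_p(N,N^{-c_0})\le CB_{k+1}N^{\zeta-c_0}+N^{1-\gamma/p}. \tag{5}$$
Apply (4) with $t=\lfloor N/2\rfloor$ and $n=\lceil N/2\rceil$. For $p=2$, additivity of variance gives
$$B_{k+1}\le\max\Big\{B_k,\;2^{1/2-\zeta}B_k+C2^{-c_0k}B_{k+1}+C2^{k(1-\gamma/2-\zeta)}\Big\}.$$
If $\gamma>1$, the coefficient $2^{1/2-\zeta}$ equals $1$ and the last term is summable. If $\gamma<1$, the coefficient is less than $1$ and the last term is bounded. In both cases $\sup_kB_k<\infty$.

Now let $\gamma>1$ and $2<p<\min(3,2\gamma)$. The inequality $|a+b|^p\le|a|^p+|b|^p+C(|a|^{p-1}|b|+|a||b|^{p-1})$ and the case $p=2$ give
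$$\|\bar Y_t+\bar Y_n'\|_p\le\big(\|\bar Y_t\|_p^p+\|\bar Y_n\|_p^p\big)^{1/p}+C\sqrt N .$$
Hence $B_{k+1}\le\max\{B_k,\;2^{1/p-1/2}B_k+C2^{-c_0k}B_{k+1}+C\}$. Again $B_k$ is bounded. ∎

We will use an elementary fact:

> If $|a_{t+n}-a_t-a_n|\le C(t+n)^b$ with $0\le b<1$, then $a_n=\lambda n+O(n^b)$ for some $\lambda$.

Indeed, $\lim_k2^{-k}a_{2^kn}$ exists, differs from $a_n$ by $O(n^b)$, and is additive in $n$.

### Proof of Theorem 3(c)

By Lemma 7, (4) and this fact, $m_n=un+O(n^{1-\gamma/2})$ for some $u$. Hence $\mathbb E(Y_n-un)^2\le Cn^{2-\gamma}$. Chebyshev's inequality and Borel–Cantelli give $Y_n/n\to u$ almost surely along $n=k^d$, for an integer $d>1/\gamma$. Since the steps are bounded, the whole sequence converges. Take $v=2u-1$. ∎

### Proof of Theorem 3(a)

Let $\gamma>1$. By (5) and Lemma 7, for $p=2$ the right sides of (3) and (4) can be taken to be $CN^{1/2-c}$.

**Mean and variance.** Since $S_2(N)\le C\sqrt N$, (4) gives
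$$|\operatorname{Var}Y_{t+n}-\operatorname{Var}Y_t-\operatorname{Var}Y_n|\le C(t+n)^{1-c}.$$
By the elementary fact, there are $u$ and $\tau\ge0$ with
$$m_n=un+O(n^{1/2-c}),\qquad \operatorname{Var}Y_n=\tau^2n+O(n^{1-c}). \tag{6}$$
Set $v=2u-1$ and $\sigma=2\tau$.

**One-time marginals.** Split $N$ into two nearly equal integers, and repeat until the pieces have size of order $N^{1/4}$. At level $i$ we have a sum of $2^i$ independent variables. By (4), each can be replaced by a sum of two independent variables, with an error of $L^2$ norm at most $C(N2^{-i})^{1/2-c}$.

Choose these couplings independently. The errors are then independent and centred, so their sum has norm at most $C\sqrt N(N2^{-i})^{-c}$. Summing over levels gives
$$W_2(\bar Y_N,\Sigma_N)\le CN^{1/2-c/4}, \tag{7}$$
where $\Sigma_N$ is a sum of independent centred variables bounded by $CN^{1/4}$. By (6), $\operatorname{Var}\Sigma_N=\tau^2N+O(N^{1-c/4})$. Lindeberg's theorem now gives $\bar Y_N/\sqrt N\Rightarrow\mathcal N(0,\tau^2)$.

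If $\tau>0$, the Berry–Esseen theorem applies to $\Sigma_N$ with error $O(N^{-1/4})$. With (6), (7) and Chebyshev's inequality, this gives the polynomial rate claimed in part (b).

**Finite-dimensional distributions.** Fix $0<t_1<\dots<t_k$ with $k\ge2$, and put $N=\lfloor nt_k\rfloor$ and $t=\lfloor nt_{k-1}\rfloor$. By (3), up to errors $o(\sqrt n)$ in $L^2$, we may replace $Y_t$ by $J$ and the last centred increment by $F_{t,N-t}(J)$.

For large $n$, both $J$ and the earlier positions $Y_{\lfloor nt_i\rfloor}$, $i\le k-2$, depend only on times $<t-r_N$. Lemma 4, applied to real and imaginary parts, shows that the joint characteristic function factorises up to $o(1)$. Induction on $k$ gives the Brownian finite-dimensional distributions.

**Tightness.** Fix $p>2$ as in Lemma 7, and let $N=2^k$. For $0\le i\le k$ and $n=N2^{-i}$, let
$$\Delta_i=\max_{t\in\{0,n,\dots,N-n\}}|Y_{t+n}-Y_t-un| .$$
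Then $Y^*:=\max_{t\le N}|Y_t-ut|\le\sum_i\Delta_i$.

Put $b=\frac12(\frac12-\frac1p)$ and $\varepsilon_i=c2^{-bi}$, with $c$ chosen so that $\sum_{i\ge0}\varepsilon_i\le\frac12$. For each of the $2^i$ values of $t$, apply the first bound of Lemma 5 to $\Psi=\Phi_{t,t+n}-un$ at $j=\lfloor ut\rfloor$. This gives
$$\|\Delta_i\|_p\le\varepsilon_i(\|Y^*\|_p+1)+C2^{i/p}\varepsilon_i^{-1}\sqrt{N2^{-i}}\le\varepsilon_i(\|Y^*\|_p+1)+C2^{-bi}\sqrt N .$$
Summing over $i$ gives $\|Y^*\|_p\le C\sqrt N$, and therefore $\|\Delta_i\|_p\le C2^{-bi}\sqrt N$.

Every increment of $Y_t-ut$ over a subinterval of $[0,N]$ of length at most $N2^{-i}$ is bounded by $2\sum_{i'\ge i}\Delta_{i'}$. This proves tightness, since any time horizon can be rounded up to a power of two. ∎

## 4. The variance is positive

We now prove the remaining assertion of Theorem 3(b). Assume $\gamma>1$ and $q>0$, and suppose for contradiction that $\tau=0$. We will show that averages of $\bar Y$ over two separated time windows must then almost coincide, at a suitable scale. This will contradict mixing.

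Fix $1<p<\min(2,\gamma)$, and write $\|\cdot\|=\|\cdot\|_p$ and $S=S_p$. With this choice, the error $N^{1-\gamma/p}$ in (2) is at most $1$.

We use the 2-uniform convexity of $L^p$ for $1<p\le2$ [4]:
$$\|A+B\|^2+\|A-B\|^2\ge2\|A\|^2+2(p-1)\|B\|^2.$$
It implies that $s\mapsto\|A+sB\|^2-(p-1)s^2\|B\|^2$ is convex. Comparing this function with its tangent at $0$ gives
$$\|A+B\|^2\ge\|A\|^2+(p-1)\|B\|^2+2\|A\|^{2-p}\,\mathbb E\big[|A|^{p-1}\operatorname{sgn}(A)B\big]. \tag{8}$$
In particular (compare [14]), every martingale $(Q_i)$ satisfies
$$\|Q_k\|^2\ge(p-1)\sum_{i=1}^k\|Q_i-Q_{i-1}\|^2. \tag{9}$$

### Step 1. $S(N)=N^{o(1)}$

Let $\zeta=\limsup_n\log S(n)/\log n$. By (6) and $\tau=0$, we have $0\le\zeta<\frac12$.

Let $d\ge2$ be an integer. Applying (4) $d-1$ times shows that $\bar Y_{dn}$ is within $W_p$-distance $Cd\,\mathcal E_p(dn,1/d)$ of a sum of $d$ independent copies of $\bar Y_n$. By (9), that sum has norm at least $\sqrt{(p-1)d}\,\|\bar Y_n\|$. Thus
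$$S(n)\le Cd^{-1/2}S(dn)+C_dS(r_{dn}),$$
with $C$ independent of $d$.

Take $\zeta<a<a'<\frac12$, and choose $d$ with $Cd^{-1/2}\le d^{-a'}$. Then $S(n)\le d^{-a'}S(dn)+C'n^{\theta a}$. Iterating, and using $d^{-ka'}S(d^kn)\to0$ as $k\to\infty$, we get $S(n)\le C''n^{\theta a}$. Letting $a\downarrow\zeta$ gives $\zeta\le\theta\zeta$, so $\zeta=0$.

### Step 2. Time-averaged trajectories

Fix $\theta<\theta_1<\theta_2<1$, and let $N$ be large. Let $T$ be uniform on $\{N,\dots,2N-1\}$ and independent of $\eta$. Define
$$z^\ell_t=\frac1\ell\sum_{i=0}^{\ell-1}\bar Y_{t+i},\qquad D(\ell,n)=\|z^\ell_{T+n}-z^\ell_T\|,\qquad b(\ell)=D(\ell,\ell).$$
By Step 1, uniformly in $\ell,n,|s|\le2N^{\theta_2}$,
$$D(\ell,n)\le N^{o(1)},\qquad \|z^\ell_{T+s+n}-z^\ell_{T+s}\|=D(\ell,n)+o(1). \tag{10}$$
Indeed, shifting $T$ by $s$ changes the $p$-th power of the norm by at most $N^{\theta_2-1+o(1)}$.

**Claim.** There are constants $\lambda>1$ and $C$ such that, for large $N$, all $\ell\ge r_N$ and all $2\ell\le n\le N^{\theta_2}$,
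$$D(\ell,2n)\ge\lambda D(\ell,n)-C(b(\ell)+1). \tag{11}$$

*Proof.* Write $z=z^\ell$, $D=D(\ell,n)$ and $\hat b=b(\ell)+1$. By (10), $\|z_T-z_{T-2\ell}\|\le2\hat b$. Define
$$Z_t(y)=\frac1\ell\sum_{i=0}^{\ell-1}\Phi_{t,t+i}(y),\qquad w_t=Z_t(Y_t),\qquad I_t(j)=\min\{y\in\mathbb Z:Z_t(y)\ge j\}.$$
The map $Z_t$ is nondecreasing, $y\le Z_t(y)\le y+\ell$, and $z_t=w_t-\mathbb Ew_t$.

For $j\in\mathbb Z$ put
$$\Psi_t(j)=Z_{t+n}\big(\Phi_{t,t+n}(I_t(j))\big)-\kappa,\qquad \Gamma_t(j)=\Psi_t(j)-j .$$
The field $\Gamma$ is stationary in $(j,t)$, and we choose the constant $\kappa$ so that it is centred. Let $g=\|\Gamma_0(0)\|$. The map $\Psi_t$ is nondecreasing. The variable $\Gamma_t(j)$ is $O(N)$, and it depends only on $\eta$ at times $\ge t$ within distance $O(N)$ of $(j,t)$.

Since $I_t(\lfloor w_t\rfloor)\le Y_t<I_t(\lfloor w_t\rfloor+1)$, monotonicity gives
$$\Psi_t(\lfloor w_t\rfloor)\le w_{t+n}-\kappa\le\Psi_t(\lfloor w_t\rfloor+1). \tag{12}$$

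For $N\le t<2N$, let $J_t=\lfloor z_{t-2\ell}+\mathbb Ew_t\rfloor$. It depends only on times $<t-\ell\le t-r_N$, and $|w_t-J_t|\le|z_t-z_{t-2\ell}|+1$. Let $L_t^K$ be the function of Lemma 5 associated with $\Psi_t$. By (12),
$$|w_{t+n}-w_t-\kappa-\Gamma_t(J_t)|\le(K+1)\big(|z_t-z_{t-2\ell}|+2\big)+L_t^K(J_t). \tag{13}$$
Lemma 5 and (2) give
$$\|L_t^K(J_t)\|\le CK^{-1/3}g+C,\qquad |\mathbb E\Gamma_t(J_t)|\le C,\qquad \big|\|\Gamma_t(J_t)\|-g\big|\le C .$$
Subtracting the mean of the expression on the left of (13), we obtain
$$z_{t+n}-z_t=\Gamma_t(J_t)+R_t,\qquad \|R_t\|\le CK\big(\|z_t-z_{t-2\ell}\|+1\big)+CK^{-1/3}g .$$
Averaging over $t$ gives $\|R_T\|\le CK\hat b+CK^{-1/3}g$ and $g\le D+\|R_T\|+C$. So for any $\varepsilon>0$, a sufficiently large $K$ gives
$$\|R_T\|\le\varepsilon D+C_\varepsilon\hat b. \tag{14}$$

Let $A_t=z_{t-2\ell}-z_{t-n}$, which also depends only on times $<t-r_N$. By Lemma 4,
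$$\big|\mathbb E\big[|A_t|^{p-1}\operatorname{sgn}(A_t)\,\Gamma_t(J_t)\big]\big|\le CN^{p-\gamma}.$$
Since $p<\gamma$ and $\|A_T\|\le N^{o(1)}$, inequality (8) gives, for large $N$,
$$\|A_T+\Gamma_T(J_T)\|^2\ge\|A_T\|^2+(p-1)\|\Gamma_T(J_T)\|^2-1 .$$
By (10) and (14), both norms on the right are at least $(1-\varepsilon)D-C_\varepsilon\hat b$. Finally,
$$z_{t+n}-z_{t-n}=A_t+\Gamma_t(J_t)+R_t+(z_t-z_{t-2\ell}).$$
Using (10) and (14) once more,
$$D(\ell,2n)\ge\big(\sqrt p\,(1-\varepsilon)-\varepsilon\big)D-C_\varepsilon\hat b .$$
Since $p>1$, a small fixed $\varepsilon$ gives (11). ∎

For $2\ell\le n\le N^{\theta_1}$, iterate (11) $k=\lfloor(\theta_2-\theta_1)\log_2N\rfloor$ times. This gives
$$D(\ell,n)\le\frac{C}{\lambda-1}(b(\ell)+1)+\lambda^{-k}D(\ell,2^kn).$$
The last term is $o(1)$ by (10). Hence there is a constant $C_0$ such that, for large $N$,
$$D(\ell,n)\le C_0(b(\ell)+1)\quad\text{whenever }\ell\ge r_N\text{ and }n\le N^{\theta_1}\text{ is a multiple of }\ell. \tag{15}$$
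The cases $n=0$ and $n=\ell$ are trivial.

### Step 3. At some scale, $b$ is small

Fix an integer $k$, and suppose $r_N\le\ell\le2^{-k}N^{\theta_1}$. Let $V$ be uniform on $\{0,\dots,2^k-1\}$ and independent of $(\eta,T)$. Put
$$V_i=2^i\lfloor V/2^i\rfloor,\qquad Q_i=z^{2^i\ell}_{T+\ell V_i}-z_T^\ell .$$
Reveal $(\eta,T)$ first, and then the binary digits of $V$ starting from the most significant. For this filtration, $Q_k,Q_{k-1},\dots,Q_0$ is a martingale. With $T'=T+\ell V_{i+1}$,
$$|Q_i-Q_{i+1}|=\tfrac12\big|z^{2^i\ell}_{T'+2^i\ell}-z^{2^i\ell}_{T'}\big| .$$
By (10), this increment has norm $\frac12b(2^i\ell)+o(1)$. By (15), $\|Q_0\|\le C_0(b(\ell)+1)$. So (9) gives
$$\min_{0\le i<k}b(2^i\ell)\le\frac{2C_0}{\sqrt{(p-1)k}}\,(b(\ell)+1)+o(1).$$

Put $\varepsilon=q/30$, and fix $k$ so that the fraction is at most $\varepsilon/2$. For large $N$, every $\ell$ as above then admits $\ell'\in[\ell,2^k\ell]$ with $b(\ell')\le\varepsilon(b(\ell)+1)$.

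Iterate this from $\ell_0=r_N$. After $j$ steps, $b(\ell_j)\le\varepsilon^jb(\ell_0)+2\varepsilon$. Since $b(\ell_0)\le N^{o(1)}$, the first term is at most $\varepsilon$ after $j=o(\log N)$ steps. During these steps $\ell_j\le2^{kj}r_N=N^{\theta+o(1)}$, so we remain in the permitted range. Thus, for every large $N$, there is $\ell\in[r_N,N^{\theta_1}]$ with
$$b(\ell)\le q/10 . \tag{16}$$

### Step 4. The contradiction

Take this $\ell$, and let $z,Z,w$ be as in Step 2. Fix $N\le t<2N$.

The position $Y_t$ belongs to $\mathcal O=\phi_{t-1}(\mathbb Z)$. A site $y$ is missing from $\mathcal O$ exactly when $\eta(y-1,t-1)=0$ and $\eta(y,t-1)=1$. This event has probability $q$.

For $j\in\mathbb Z$, let $H_j$ be the indicator that $Z_t(y)\in[\frac{j-1}2,\frac{j+1}2)$ for some $y\in\mathcal O$. It depends only on times $\ge t-1$, and only sites $y$ within distance $\ell+1$ of $j/2$ are relevant. The interval has length one, so stationarity gives
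$$\mathbb EH_j\le\sum_y\mathbb P\Big(0\in\mathcal O,\ y+Z_t(0)\in\big[\tfrac{j-1}2,\tfrac{j+1}2\big)\Big)=1-q .$$

Let $J$ be a nearest integer to $2(z_{t-2\ell}+\mathbb Ew_t)$. It depends only on times $<t-1-r_N$. If $|z_t-z_{t-2\ell}|<\frac14$, then $|Z_t(Y_t)-J/2|<\frac12$, so $H_J=1$. Lemma 4 therefore gives
$$\mathbb P\big(|z_t-z_{t-2\ell}|\ge\tfrac14\big)\ge q-CN^{-\gamma}.$$
Averaging over $t$ and using (10),
$$2b(\ell)+o(1)\ge\|z_T-z_{T-2\ell}\|\ge q/4-o(1).$$
This contradicts (16). Hence $\tau>0$, and Theorem 3 is proved. ∎

## 5. Proof of Theorem 1

Let $2\le r\le N$ be an integer, and apply (D$_\alpha$) to $R=[-N,N]\times[-N,-1]$. For the field $\omega'$, all the covariances in the definition of $\mu(N,r)$ vanish. Replacing $\omega'$ by $\omega$ changes $\mathbb E\sum_jG_jH_j$ by at most $2\mathbb P(\omega'\ne\omega)$. It changes $\sum_j\mathbb EG_j\,\mathbb EH_j$ by at most $4\mathbb P(\omega'\ne\omega)$. Therefore
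$$\mu(N,r)\le CN^2r^{-\alpha}.$$
So (M$_\gamma$) holds for every $0<\gamma<\alpha-2$, with $\theta_0=(2+\gamma)/\alpha$. Parts (a) and (c) now follow from Theorem 3.

For part (b), it remains to examine the case $q=0$. In that case $\eta(y,0)\ge\eta(y+1,0)$ almost surely for all $y$. It follows that $\mathbb E[(1-\omega(0,0))\,\omega(2y,0)]=0$ for all $y\ge1$. Let $y\to\infty$, and use (D$_\alpha$) with a unit square containing the origin. We get $(1-\mathbb E\omega(0,0))\,\mathbb E\omega(0,0)=0$. Hence $\omega$ is one of the two excluded environments. ∎

## 6. Proof of Theorem 2

We use a variant of the confetti model of [1] in which the largest piece lies on top. Take two independent Poisson processes of squares $u+[-\rho,\rho]^2$, one red and one blue. Each has intensity $du\,\rho^{-\alpha-1}d\rho$ on $\mathbb R^2\times[1,\infty)$. Since $\alpha>2$, every site lies in finitely many squares. Let $f$ equal $1$ or $-1$ at a site according as the largest square containing it is red or blue. Let $f=0$ at uncovered sites.

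**The hypotheses.** Stationarity and the two symmetries are clear. They imply that $X$ and $-X$ have the same law. The field is increasing in the red process and decreasing in the blue one. So FKG follows from the Harris–FKG inequality for Poisson processes [11, Theorem 20.4].

Given a rectangle $R$ and $r\ge2$, delete the squares that meet $R$ and have $\rho>r/4$. No remaining square meets both $A\subset R$ and a set $B$ at distance greater than $r$ from $A$. This gives the required independence. The probability that any square is deleted is at most
$$2\int_{r/4}^\infty(w+2\rho)(h+2\rho)\rho^{-\alpha-1}d\rho\le C(w+r)(h+r)r^{-\alpha}.$$
Thus (D$_\alpha$) holds.

**Large displacements.** Let $r\le n$ be a large integer. With probability at least $c\min(1,nr^{1-\alpha})$, there is a red square with centre in $[-r,r]\times[0,n]$ and $\rho\in[3r,4r]$. Choose one using only the red process, and let $t$ be the integer part of the time coordinate of its centre. This square contains $Q=[-2r,2r]\times[t,t+r]$.

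The mean number of blue squares with $\rho\ge3r$ that meet $Q$ is $O(r^{2-\alpha})$. So, with conditional probability at least $c$, there are none, and then $f=1$ on $Q$.

In such an environment, either $|X_t|>r$, or the next $r$ steps of the walk are independent with mean $2\delta$. In the second case $X_{t+r}-X_t\ge\delta r$ with probability at least $\frac12$, once $r\ge r_0(\delta)$. Hence
$$\mathbb P\Big(\max_{s\le2n}|X_s|\ge\delta r/2\Big)\ge c\min(1,nr^{1-\alpha}). \tag{17}$$

Taking $r$ to be a large multiple of $n^{1/(\alpha-1)}$ gives the last assertion of the theorem.

Taking $r=\lceil K\sqrt n\rceil$ and using $\alpha\le3$ gives, for every $K\ge1$,
$$\liminf_{n\to\infty}\mathbb P\Big(\max_{s\le2n}|X_s|\ge\tfrac12\delta K\sqrt n\Big)\ge cK^{-2}.$$
In an invariance principle, symmetry would force $v=0$. The maximum of the limit would have Gaussian tails, which contradicts this bound for large $K$.

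Finally, the same construction with $r=n$ shows that $f=1$ on $[-2n,2n]\times[0,n]$ with probability at least $cn^{2-\alpha}$. In such an environment $X_n$ has mean $2\delta n$. Therefore $\operatorname{Var}X_n=\mathbb EX_n^2\ge c\delta^2n^{4-\alpha}$. ∎
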